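\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\DI}{\mathrm{DI}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Hausdorff dimension of singular vectors on curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11J83; Secondary 11J13, 11K55, 37A17.}
\keywords{Diophantine approximation on manifolds, singular vector, Hausdorff dimension, homogeneous dynamics}

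\begin{abstract}
Let $M$ be a $C^2$ submanifold of $\R^n$ of codimension $m$ whose second fundamental form has rank at least $20m+100$ in every normal direction. We prove that the singular vectors on $M$ form a set of Hausdorff dimension $\dim M-\frac{n}{n+1}$. Thus they have the same codimension in $M$ as Cheung and Chevallier found in $\R^n$. The result applies to spheres of large dimension and to generic manifolds of small codimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge 2$. By Dirichlet's theorem, for every $x\in\R^n$ and $T>1$ there is $(p,q)\in\Z^n\times\Z$ with $0<q\le T$ and $\max_i|qx_i-p_i|\le T^{-1/n}$. For $0<\eps<1$ let $\DI(\eps)$ be the set of $x$ for which the stronger system
\[
\max_i|qx_i-p_i|<(\eps/T)^{1/n},\qquad 0<q<T
\]
has an integer solution for all large $T$. The elements of $\Sing=\bigcap_\eps\DI(\eps)$ are the singular vectors.

The size of $\Sing$ in the whole space is well understood. Cheung \cite{c11} (for $n=2$) and Cheung and Chevallier \cite{cc} proved that its Hausdorff codimension is $\frac n{n+1}$. Matrices were treated in \cite{kklm,dfsu}. Liao, Shi, Solan and Tamam \cite{lsst} found the dimension for weighted approximation in $\R^2$, and the formula they proposed in higher dimensions was proved by Kim and Park \cite{kp} and Yang and Zhu \cite{yz}.

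Much less is known when $x$ is confined to a submanifold. Almost no point of a parabola is singular \cite{ds}, and the same holds on every nondegenerate manifold \cite{kw}. Kleinbock, Moshchevitin and Weiss \cite{kmw} found uncountably many totally irrational singular vectors on analytic manifolds of dimension at least two that lie in no rational hyperplane. Upper bounds for the dimension were obtained by Shah and Yang \cite{sy} on affine subspaces, and by Khalil on certain curves in homogeneous spaces \cite{kh1} and on self-similar sets \cite{kh2}. We know of no curved manifold for which the exact dimension has been published.

In this paper we determine it under a curvature condition. A $C^2$ submanifold $M\subset\R^n$ is called \emph{$\kappa$-curved} if, at every point and in every nonzero normal direction, its second fundamental form has rank at least $\kappa$. For a hypersurface this means that at least $\kappa$ principal curvatures are nonzero. Conditions of this kind are used in counting rational points near manifolds \cite{huang,sya}.

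\begin{thm}\label{thm:main}
Let $M$ be a nonempty $C^2$ submanifold of $\R^n$ of dimension $k$ and codimension $m\ge1$. If $M$ is $(20m+100)$-curved, then
\[
\dim_H(M\cap\Sing)=k-\frac{n}{n+1}.
\]
\end{thm}

\begin{cor}\label{cor:sphere}
If $n\ge121$, the singular vectors on any $C^2$ hypersurface of $\R^n$ with nonvanishing Gaussian curvature, in particular on any sphere, form a set of Hausdorff dimension $n-2+\frac1{n+1}$.
\end{cor}

\begin{rem}
Since $k-\frac n{n+1}>k-1$, the curvature condition may fail on a closed subset of dimension at most $k-1$. For the same reason the totally irrational singular vectors on $M$ have the same dimension. Symmetric matrices of corank $j$ have codimension $j(j+1)/2$, so the condition holds for a generic $2$-jet once $k\ge22m+100$. Some hypothesis is needed, as every point of a rational hyperplane is singular. The constant $20m+100$ has not been optimized, but the method does require many nonzero curvatures. It says nothing about curves or surfaces.
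\end{rem}

The proof is dynamical. Put $d=n+1$, $c=n/d$ and
\[
g_t=\begin{pmatrix}2^{t/d}I_n&0\\0&2^{-nt/d}\end{pmatrix},\qquad
h(x)=\begin{pmatrix}I_n&x\\0&1\end{pmatrix},\qquad
\Lambda_t(x)=g_th(x)\Z^d .
\]
By Dani's correspondence \cite{d85}, $x$ is singular if and only if the length $\lambda_1(\Lambda_t(x))$ of a shortest nonzero vector tends to $0$. Up to time $r$ the orbit depends, within a bounded distance, only on the position of $x$ at scale $2^{-r}$. In $\R^n$, staying in the cusp for time $r$ has probability about $2^{-cr}$, and the upper bound follows from the contraction of a height function \cite{kklm}.

The main difficulty is the upper bound on $M$. If one averages only along a tangent plane, the contraction is too weak. A long excursion of one lattice vector is then charged for $k$ coordinates instead of $n$. The other $m$ coordinates express that a rational point happens to lie very close to $M$. This coincidence must be shown to have its expected probability even after conditioning on the whole past of the orbit, which is itself an exponentially rare event.

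Our solution is a thickening theorem (Theorem \ref{thm:thick}). It bounds the measure on $M$ of a condition on the orbit, up to a time slightly larger than $r$, by its average over the $2^{-r}$-neighbourhood of $M$. The error is much smaller than $2^{-cr}$. To prove it, we cut $M$ into pieces of size $2^{-2r/3}$, which are flat at the relevant scale, and move each piece by the integer matrix that reduces its lattice. In these coordinates the future of the orbit is described by a single set, common to all pieces whose lattices have the same shape. The pieces become a large family of planes slicing this set. A lattice point count shows that their normal spaces are well spread (Proposition \ref{prop:spread}). An $L^2$ estimate then shows that the high frequencies of the set contribute almost nothing to the sum of the slices. This last step is the $L^2$ method of projection theory \cite{falconer}, in the high--low form of \cite{gsw}. Linearizing a manifold on small pieces is also a familiar device; see \cite{by}.

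For the lower bound we follow a chain of rational hyperplanes, as in Khintchine's construction (see \cite{kmw}). The orbit approaches one hyperplane for a time $s$ and is then free for a time $s/n$, as in the optimal templates of \cite{dfsu}. The thickening theorem is used again to show that the construction rarely gets stuck.

The upper bound is stable in $\eps$. This gives the following counterpart of the results on Dirichlet improvable vectors in \cite{c11,cc,lsst,yz}, without a rate of convergence.

\begin{thm}\label{thm:improve}
Let $M$ be as in Theorem \ref{thm:main}, and let $V$ be a nonempty relatively compact open subset of $M$. Then
\[
\lim_{\eps\to0}\dim_H\big(V\cap\DI(\eps)\big)=k-\frac n{n+1}.
\]
\end{thm}

Section \ref{sec:height} contains the estimates in $\R^n$. In \S\ref{sec:count} we count rational subspaces near $M$ and show that the normal spaces are well spread. The thickening theorem is proved in \S\ref{sec:thick}. The lower bound is given in \S\ref{sec:lower}. In \S\ref{sec:upper} we deduce the upper bound and finish the proofs of Theorems \ref{thm:main} and \ref{thm:improve}.

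\section{Lattices and height function}\label{sec:height}

\subsection{Notation}
Times are nonnegative integers and logarithms are to base $2$. Covectors are rows, and $|\cdot|$ is the Euclidean norm on vectors, covectors and exterior powers. Implied constants may depend on $n$, on the chart of $M$ chosen in \S\ref{sec:count}, and on parameters which have been fixed.

For a unimodular lattice $\Lambda\subset\R^d$ let $\lambda_1\le\dots\le\lambda_d$ be its successive minima. Let $1/\alpha_i$ be the least covolume of a subgroup of rank $i$, so that $\alpha_0=\alpha_d=1$, and put $\alpha=\max_i\alpha_i$. We use the following standard facts (see \cite{cassels}). One has $\alpha_i^{-1}\asymp\lambda_1\cdots\lambda_i$, and the covering radius is $O(\lambda_d)$. The dual lattice satisfies $\lambda_i(\Lambda^*)\asymp\lambda_{d+1-i}(\Lambda)^{-1}$ and $\alpha(\Lambda^*)=\alpha(\Lambda)$. Moreover
\begin{equation}\label{eq:alpha}
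\prod_i\max(1,\lambda_i)\asymp\alpha(\Lambda),\qquad
\sharp\{v\in\Lambda:|v|\le T\}\ll T^d\alpha(\Lambda)\quad(T\ge1).
\end{equation}
The height of a rational subspace is the covolume of its integer points. By Schmidt \cite{schmidt}, there are $O(H^d)$ proper nonzero rational subspaces of $\R^d$ of height at most $H$.

The \emph{profile} of $x$ is $P_t(x)=(\log\lambda_i(\Lambda_t(x)))_{1\le i\le d}$. Each coordinate changes by at most $1$ in unit time. We have
\begin{equation}\label{eq:rescale}
\Lambda_{t+s}(x+2^{-t}y)=g_sh(y)\Lambda_t(x).
\end{equation}
In particular $P_t(x)=P_t(x')+O(1)$ for all $t\le R$ if $|x-x'|\ll2^{-R}$. We refer to this as \emph{shadowing}.

Let $\xi_y=(-y,1)=h(y)^{-1}e_d$. For $w\in\wedge^i\R^d$ one has $|g_sw|\asymp2^{is/d}\max(|w\wedge e_d|,2^{-s}|w|)$. Hence, for $y$ and $A\in SL_d(\R)$ in fixed compact sets,
\begin{equation}\label{eq:norm}
|g_sh(y)Aw|\asymp2^{is/d}\max\big(|w\wedge A^{-1}\xi_y|,\ 2^{-s}|w|\big).
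\end{equation}

\subsection{Contraction}
The next lemma is a form of the integral inequality of Kadyrov, Kleinbock, Lindenstrauss and Margulis \cite{kklm} for the height function of \cite{emm}. We include a proof because we need the height at the final time. The lemma holds for every $n\ge1$.

\begin{lem}\label{lem:contract}
For every $\eta>0$ there is $\eps>0$ with the following property. Fix $b\ge1$. For a unimodular lattice $\Lambda$ and $\ell\ge0$ let $Y$ be the set of $y\in\R^n$ with $|y|\le b$ and $\lambda_1(g_sh(y)\Lambda)\le\eps$ for $0\le s\le\ell$. Then
\[
\int_Y\lambda_1(g_\ell h(y)\Lambda)^{-n}\,dy\ll2^{-(c-\eta)\ell}\lambda_1(\Lambda)^{-n}.
\]
\end{lem}

\begin{proof}
After cutting and translating, we may assume that $y$ ranges over $[0,1]^n$. Let $\tau\ge1$ and $1\le i\le n$, and let $w\in\wedge^i\R^d$ be decomposable, with subspace $W$. Then $|w\wedge\xi_y|=|w|\dist(\xi_y,W)$, and this distance is at most $\delta$ on a set of volume $O(\delta^{d-i})$. Since $n/i\le d-i$, formula \eqref{eq:norm} gives
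\begin{equation}\label{eq:wedge}
\int_{[0,1]^n}|g_\tau h(y)w|^{-n/i}\,dy\ll\tau2^{-c\tau}|w|^{-n/i}.
\end{equation}

Let $\sigma$ be large in terms of $\tau$, and put
\[
\hgt(\Lambda)=\max_{1\le i\le n}2^{n\sigma i}\alpha_i(\Lambda)^{n/i}.
\]
This is comparable to $\lambda_1(\Lambda)^{-n}$, with constants depending on $\sigma$. Suppose that $\Lambda'=g_\tau h(y)\Lambda$ has $\lambda_1\le2^{-n\sigma}$. Write $\hgt(\Lambda')=2^{nF}$, with the maximum attained at $i$. Then $F\ge d\sigma$, so $\log\alpha_l(\Lambda')\le l(F-\sigma l)$ for $0\le l\le d$, with equality for $l=i$.

Suppose that two distinct primitive subgroups of $\Lambda'$ of rank $i$ have covolume at most $K/\alpha_i$. Their intersection and sum have ranks $i-j$ and $i+j$ with $j\ge1$, and the product of these two covolumes is at most $K^2/\alpha_i^2$ by \cite[Lemma 5.6]{emm}. Thus $K^2\ge\alpha_i^2/(\alpha_{i-j}\alpha_{i+j})\ge2^{2\sigma j^2}$, so $K\ge2^\sigma$.

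Let $w_i$ be the wedge of a subgroup of $\Lambda$ of rank $i$ and least covolume. The map $g_\tau h(y)$ distorts covolumes by $2^{O(\tau)}$. So for large $\sigma$ we must have $|g_\tau h(y)w_i|=1/\alpha_i(\Lambda')$. By \eqref{eq:wedge},
\begin{equation}\label{eq:onestep}
\int_{\{y\,:\,\lambda_1(g_\tau h(y)\Lambda)\le2^{-n\sigma}\}}\hgt(g_\tau h(y)\Lambda)\,dy\le C\tau2^{-c\tau}\hgt(\Lambda),
\end{equation}
where $C$ depends only on $n$.

Let $S_j$ be the integral of $\hgt(g_{j\tau}h(y)\Lambda)$ over the union of the dyadic cubes of side $2^{-j\tau}$ that meet $Y$, where $j\tau\le\ell$. On each cube the integrand varies by a factor depending only on $n$. If $\eps$ is small, then $\lambda_1(g_{j\tau}h(y)\Lambda)\le2^{-n\sigma}$ on these cubes. Applying \eqref{eq:onestep} in each cube, by means of \eqref{eq:rescale}, gives $S_{j+1}\le C'\tau2^{-c\tau}S_j$ with $C'=C'(n)$. Choose $\tau$ with $C'\tau\le2^{\eta\tau}$ and iterate. The last $\ell\bmod\tau$ units of time cost a constant factor.
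\end{proof}

The following consequence is needed only for the lower bound. An orbit which follows a rational hyperplane for time $\ell$ has probability about $2^{-\ell}$. The lemma says that it costs more if the lattice inside the hyperplane also stays unbalanced.

\begin{lem}\label{lem:wait}
Let $n\ge3$ and fix $b,C\ge1$. Let $r$ be large, $4r^{3/4}\le\ell\le r$ and $\lambda_1(\Lambda)\ge2^{-C\sqrt r}$. Then the set of $y$ with $|y|\le b$,
\[
\lambda_d(g_\ell h(y)\Lambda)\ge2^{\ell/d-b}\quad\text{and}\quad
\frac{\lambda_n}{\lambda_1}(g_sh(y)\Lambda)\ge2^{\sqrt r/4}\quad(r^{3/4}\le s\le\ell)
\]
has volume at most $2^{-5\ell/4+O(r^{3/4})}$.
\end{lem}

\begin{proof}
By duality, the first inequality gives a primitive $G=(\bar G,G_d)\in\Lambda^*$ with $|\bar G|\ll1$ and $|G\xi_y|\ll2^{-\ell}$. Hence $|G|\ll1$. Since $\lambda_1(\Lambda^*)\ge2^{-O(\sqrt r)}$, there are $2^{O(\sqrt r)}$ choices of $G$, and $|\bar G|\ge2^{-O(\sqrt r)}$. Fix $G$. Then $y$ lies within $2^{-\ell+O(\sqrt r)}$ of a point $y'$ of the hyperplane $\Pi=\{y':G\xi_{y'}=0\}$, and $y'$ shadows $y$ up to time $\ell/2$. After a translation we may assume that $0\in\Pi$.

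The group $\Gamma=\Lambda\cap\ker G$ is a lattice in $\Pi\times\R$. For $y'\in\Pi$, the map $g_sh(y')$ acts on this space as a scalar multiple of the corresponding map in dimension $n-1$. The lattice $\Gamma_s=g_sh(y')\Gamma$ has covolume $v=2^{-s/d}|G|\ll1$, and all other points of $g_sh(y')\Lambda$ have norm at least $1/v$.

Let $\eps$ be given by Lemma \ref{lem:contract} in dimension $n-1$ with $\eta=1/6$. If $\lambda_1(\Gamma_s)>\eps v^{1/n}$, then $\lambda_n(\Gamma_s)\ll v^{1/n}$, so $\lambda_n/\lambda_1\ll1$ for $g_sh(y')\Lambda$. This is excluded when $s_0\le s\le\ell/2$, where $s_0=\lceil r^{3/4}\rceil$. Apply Lemma \ref{lem:contract} to the normalized lattices on each cube of side $2^{-s_0}$ in $\Pi$. At time $s_0$ they have $\lambda_1\ge2^{-O(s_0)}$, and $\frac{n-1}n-\frac16\ge\frac12$. So the possible $y'$ have $(n-1)$-volume at most $2^{-\ell/4+O(s_0)}$, and the lemma follows.
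\end{proof}

\section{Counting rational subspaces near a manifold}\label{sec:count}

Both theorems are local. After permuting coordinates, we fix a closed cube $U\subset\R^k$ and a chart
\[
x(u)=(u,f(u)),
\]
where $f$ is a $C^2$ map from a neighbourhood of $U$ to $\R^m$. With $\kappa=20m+100$, the hypothesis says that the Hessian $zD^2f(u)$ has rank at least $\kappa$ for all $u\in U$ and all nonzero rows $z\in\R^m$. In particular $k\ge\kappa$. The conormal space $N_u$ consists of the covectors
\[
\theta(u,z)=(-zDf(u),z),\qquad z\in\R^m .
\]
We write $\Lambda_t(u)$ for $\Lambda_t(x(u))$.

\subsection{Measure estimates}

\begin{lem}\label{lem:gauss}
Let $W$ be a space of covectors on $\R^n$ of dimension at most $j\le\kappa$, and let $\delta>0$. The set of $u\in U$ such that $N_u$ contains a unit covector within $\delta$ of $W$ has volume $O(\delta^{\kappa-j})$, uniformly in $W$.
\end{lem}

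\begin{proof}
We may assume that $\delta$ is small. Let $z$ range over a compact annulus. The map $\theta$ is $C^1$ and its differential has rank at least $m+\kappa$. Its composition with the projection along $W$ therefore has rank at least $m+\kappa-j$. By the inverse function theorem and compactness in $(u,z,W)$, the set of $(u,z)$ with $\dist(\theta(u,z),W)\ll\delta$ has volume $O(\delta^{m+\kappa-j})$. Above each $u$ in the statement, this set contains a $\delta$-ball of values of $z$.
\end{proof}

\begin{lem}\label{lem:apriori}
Uniformly in $t$, $Y>1$ and $0<\delta<1$, one has
\begin{align}
\vol\{u\in U:\alpha(\Lambda_t(u))\ge Y\}&\ll2^{mt}Y^{-d},\label{eq:ap1}\\
\vol\{u\in U:\lambda_1(\Lambda_t(u))\le\delta\}&\ll2^{mt/d}\delta^{k+1},\label{eq:ap2}\\
\vol\{u\in U:\lambda_d(\Lambda_t(u))\ge Y\}&\ll Y^{-d}.\label{eq:ap3}
\end{align}
\end{lem}

\begin{proof}
Suppose that $\alpha_{d-j}(\Lambda_t(u))\ge Y$, where $1\le j\le n$, and put $H=2^{jt/d}/Y$. By \eqref{eq:norm} there is a rational subspace $W$ of codimension $j$ and height $H'\ll H$ with $\dist(\xi_{x(u)},W)\ll\delta':=2^{-t}H/H'$. Note that $\delta'\le1$. In a bounded part of $\R^n$ this condition defines a set of volume $O(\delta'^j)$. Thickening the graph by $\delta'$, we see that it holds on a set of $u$ of volume $O(\delta'^{j-m})$. Summing over dyadic $H'$ with Schmidt's bound gives $O(H^d2^{-(j-m)t})$, which is \eqref{eq:ap1}.

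In \eqref{eq:ap2} there is $(p,q)\in\Z^n\times\Z$ with $|qx(u)-p|\le\delta2^{-t/d}$ and $0<q\le\delta2^{nt/d}$. For each $q$ there are $O(q^k)$ choices of $p_1,\dots,p_k$, each allowing a volume $O((\delta2^{-t/d}/q)^k)$. Summing over $q$ gives \eqref{eq:ap2}.

For \eqref{eq:ap3}, consider a function $F(u)=F_d-\bar Fx(u)$ with $|\bar F|=1$. We claim that $\vol\{|F|\le\delta\}\ll\delta$. Since $|\nabla F(u)|\asymp\dist(\bar F,N_u)$, Lemma \ref{lem:gauss} shows that $\{|\nabla F|\le2^{1-i}\}$ has volume $O(2^{-i(\kappa-1)})$. Cover $\{2^{-i-1}<|\nabla F|\le2^{-i}\}$ by disjoint cubes whose side is a small multiple of $2^{-i}$. On each cube $\nabla F$ is nearly constant, so $|F|\le\delta$ on a proportion $O(2^{2i}\delta)$ of it. The claim follows by summing over $i$.

Now if $\lambda_d\ge Y$ and $Y$ is large, there is an integer covector with $0<|\bar F|\ll2^{t/d}/Y$ and $|F(u)|\ll2^{-nt/d}/Y$. There are $O(2^{nt/d}Y^{-n})$ choices of $\bar F$, and $O(|\bar F|)$ choices of $F_d$ for each. By the claim, each pair allows a volume $O(2^{-nt/d}/(Y|\bar F|))$. This gives \eqref{eq:ap3}.
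\end{proof}

\subsection{Normal spaces in reduced coordinates}\label{sec:cells}
Let $\rho$ be a large integer. Divide $U$ into $2^{2k\rho}$ equal cubes $Q$, called \emph{cells}. Let $u_Q$ be the centre of $Q$ and put $x_Q=x(u_Q)$. By reduction theory we can write
\[
g_{2\rho}h(x_Q)=A_Qa_Q\gamma_Q .
\]
Here $A_Q$ lies in a fixed compact subset of $SL_d(\R)$, $\gamma_Q\in SL_d(\Z)$, and $a_Q$ is a diagonal matrix of determinant $1$ whose entries are integer powers of $2$. We call $a_Q$ the \emph{shape} of $Q$. There are $O(\rho^d)$ shapes. The normal space of $Q$ in reduced coordinates is the $m$-dimensional space of covectors
\[
\mathcal N_Q=(N_{u_Q}\times\{0\})A_Q .
\]
A cell is \emph{regular} if
\[
\alpha(\Lambda_\rho(u_Q))^d\le2^{(m+7)\rho}\quad\text{and}\quad\alpha(\Lambda_{2\rho}(u_Q))^d\le2^{(2m+7)\rho}.
\]
By \eqref{eq:ap1} and shadowing, the other cells have total volume $O(2^{-7\rho})$.

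\begin{prop}\label{prop:spread}
For every shape $a$ and every unit covector $\zeta$ on $\R^d$, the number of regular cells $Q$ with $a_Q=a$ and $\dist(\zeta,\mathcal N_Q)\le2^{-\rho}$ is $O(2^{(2k-m-14)\rho})$.
\end{prop}

\begin{proof}
For each such cell we have
\begin{equation}\label{eq:theta}
\zeta A_Q^{-1}=(\theta_Q,0)+O(2^{-\rho}),\qquad\theta_Q=\theta(u_Q,z_Q),\quad|z_Q|\asymp1 .
\end{equation}
Let $T\in SL_d(\R)$ multiply $\ker\zeta$ by $2^{-\rho/d}$ and the orthogonal line by $2^{\rho-\rho/d}$. Put $\Gamma=Ta\Z^d$ and $p=4m+22$. We distinguish two cases, according to how well $\zeta$ is approximated by rational subspaces.

\medskip\noindent\textbf{Case i:} $\alpha(\Gamma)^d\le2^{(d-p)\rho}$.
Sort the cells into $O(2^{n\rho})$ classes, within which $u_Q$ and $z_Q$ vary by $O(2^{-\rho})$. Fix a class and a cell $Q_0$ in it. For $Q$ in the class put $y_Q=2^\rho(x_Q-x_{Q_0})=O(1)$ and
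\[
B_Q=a\gamma_Q\big(g_\rho h(x_{Q_0})\big)^{-1}=A_Q^{-1}g_\rho h(y_Q).
\]
This map sends $\Lambda:=\Lambda_\rho(u_{Q_0})$ onto $a\Z^d$ and has norm $O(2^{\rho/d})$. Since $\theta_Q$ vanishes on the tangent space at $x_Q$, Taylor's formula gives $\theta_Qy_Q=O(2^{-\rho})$. So \eqref{eq:theta} yields
\[
\zeta B_Q=2^{\rho/d}\big((\theta_Q,0)+O(2^{-\rho})\big)=2^{\rho/d}\big((\theta_{Q_0},0)+O(2^{-\rho})\big).
\]
It follows that $T(B_Q-B_{Q_0})$ has norm $O(1)$. It maps $\Lambda$ into $\Gamma$, and it is determined by the images of $d$ independent vectors of lengths $\lambda_i(\Lambda)$. By \eqref{eq:alpha}, the number of such maps is
\[
\ll\prod_i\big(\max(1,\lambda_i(\Lambda))^d\,\alpha(\Gamma)\big)\ll\alpha(\Lambda)^d\alpha(\Gamma)^d\le2^{(m+7+d-p)\rho}.
\]
The map determines $\gamma_Q$. If $\gamma_Q=\gamma_{Q'}$, then $h(2^{2\rho}(x_Q-x_{Q'}))=A_QA_{Q'}^{-1}$ is bounded, so $\gamma_Q$ determines $Q$ up to $O(1)$ choices. The proposition follows in this case, because $n+m+7+d-p=2k-m-14$.

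\medskip\noindent\textbf{Case ii:} $\alpha(\Gamma)^d>2^{(d-p)\rho}$.
By duality, there is a primitive subgroup of $(a\Z^d)^*$ of some rank $1\le j\le n$ whose wedge $w$ satisfies $|wT^{-1}|<2^{-\rho+p\rho/d}$. Let $W$ be its span. We have
\[
|wT^{-1}|\asymp2^{j\rho/d}|w|\max\big(2^{-\rho},\dist(\zeta,W)\big).
\]
With $X=2^{(p-j)\rho/d}/|w|$, this gives
\[
X\gg1\quad\text{and}\quad\dist(\zeta,W)\ll2^{-\rho}X .
\]
If there is a regular cell of shape $a$, then $|w|\ge1/\alpha(a\Z^d)\gg2^{-(2m+7)\rho/d}$. Since $X\gg1$ and $\rho$ is large, we get $j\le p+2m+7=6m+29$.

For each cell under consideration, the subspace
\[
W_Q=Wa\gamma_Q=WA_Q^{-1}g_{2\rho}h(x_Q)
\]
is rational, of height $O(2^{2j\rho/d}|w|)$. So there are $O(2^{2j\rho}|w|^d)$ possibilities for $W_Q$. Right multiplication by $g_{2\rho}h(x_Q)$ acts as a scalar on the first $n$ coordinates of a covector. By \eqref{eq:theta}, the covector $\theta_Q$ therefore lies within $O(2^{-\rho}X)$ of the projection of $W_Q$ to these coordinates. By Lemma \ref{lem:gauss}, each possibility for $W_Q$ accounts for $O(2^{2k\rho}(2^{-\rho}X)^{\kappa-j})$ cells. As $X^{\kappa-j}\ll X^d$, the total is
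\[
\ll2^{2j\rho}|w|^d\cdot2^{(2k-\kappa+j)\rho}X^d=2^{(2k+2j+p-\kappa)\rho}.
\]
Finally $2j+p-\kappa\le16m+80-\kappa\le-m-14$.
\end{proof}

\section{Thickening}\label{sec:thick}

A \emph{constraint} of length $R$ is a sequence $K=(K_0,\dots,K_R)$ of closed subsets of $\R^d$. Let $K^b$ be the sequence of their closed $b$-neighbourhoods, and put
\[
E(K)=\{x\in\R^n:P_t(x)\in K_t\text{ for }0\le t\le R\}.
\]
Let $\delta_0=1/(100m)$.

\begin{thm}\label{thm:thick}
There is $b\ge1$ with the following property. Fix cubes $U''\subset U$ and $U'\subset\operatorname{int}U''$. For all large $r$, all $R$ with $r\le R\le(1+\delta_0)r$, and all constraints $K$ of length $R$,
\begin{multline*}
\vol\{u\in U':x(u)\in E(K)\}\\
\ll\int_{U''}\vol\{y\in\R^n:|y|\le b,\ x(u)+2^{-r}y\in E(K^b)\}\,du+2^{-2.1R}.
\end{multline*}
\end{thm}

We first use the theorem to obtain the estimate on which both of our bounds rest.

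\subsection{Orbits staying in the cusp}

\begin{prop}\label{prop:cusp}
Fix $0<\eta<1$ and a cube $U'\subset\operatorname{int}U$. There is $\eps>0$ such that the following holds for all large $R$, all $0\le r_0\le R$ and all $\Xi\ge1$. The set of $u\in U'$ with
\begin{equation}\label{eq:cusp}
\lambda_1(\Lambda_{r_0}(u))^{-n}\le\Xi,\qquad2^{-1.1t/d}\le\lambda_1(\Lambda_t(u))\le\eps\quad(r_0\le t\le R)
\end{equation}
has volume at most $\Xi\,2^{-c(R-r_0)+\eta R}$.
\end{prop}

\begin{proof}
Let $\eta'=\eta/4$ and $R_0=\max(r_0,\lceil\eta'R\rceil)$. Choose times $R_0<\dots<R_J=R$ with $R_{i+1}\le(1+\delta_0)R_i$, where $J$ is bounded in terms of $\eta$ and $m$. From a fixed finite chain, choose cubes $U'=U_J\subset\dots\subset U_0\subset U$, each in the interior of the next.

Let $C$ be large in terms of $b$. Let $G_i$ be the set of $u\in U_i$ that satisfy \eqref{eq:cusp} up to time $R_i$, with every bound on $\lambda_1$ relaxed by the factor $C^{J-i}$. Take $\eps$ so small that Lemma \ref{lem:contract} holds for $\eta'$ and $C^J\eps$. Put
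\[
Z_i=\int_{G_i}\lambda_1(\Lambda_{R_i}(u))^{-n}\,du .
\]

Split $G_{i+1}$ into $O(R)$ parts on which $\lambda_1(\Lambda_{R_{i+1}})$ varies by a factor at most $2$. Each part is defined by a constraint. Apply Theorem \ref{thm:thick} to it with the times $R_i$ and $R_{i+1}$, and multiply by the value of $\lambda_1^{-n}$, which is $O(2^{1.1R_{i+1}})$. By shadowing, the inner volume vanishes unless $u\in G_i$. In that case it is estimated by \eqref{eq:rescale} and Lemma \ref{lem:contract}. We obtain
\[
Z_{i+1}\ll R\big(2^{-(c-\eta')(R_{i+1}-R_i)}Z_i+2^{-R_{i+1}}\big).
\]
Also $Z_0\ll\Xi\,2^{1.1\eta'R}$. Iterating, we find
\[
Z_J\ll R^J\,\Xi\,2^{-(c-\eta')(R-R_0)+1.1\eta'R}\ll R^J\,\Xi\,2^{-c(R-r_0)+3.1\eta'R}.
\]
Since $\vol G_J\ll Z_J$, the proposition follows.
\end{proof}

\subsection{Proof of the thickening theorem}
Let $\rho=\lfloor r/3\rfloor$ and $\Delta=R-2\rho$. Then
\begin{equation}\label{eq:sizes}
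R\le3.03\rho+O(1),\qquad m\Delta\le(m+0.03)\rho+O(1).
\end{equation}
Let $E'=\{u\in U':x(u)\in E(K)\}$. We use the cells of \S\ref{sec:cells} and discard the irregular ones, whose volume is $O(2^{-7\rho})$. Fix a shape $a$, and let $\mathcal Q$ be the set of regular cells of shape $a$ that meet $E'$.

\medskip\noindent\textbf{Step 1: one set for all cells.}
For $u\in Q$ put $y(u)=2^{2\rho}Dx(u_Q)(u-u_Q)$. This is a bounded vector in the tangent space $T_Q$ at $x_Q$, and
\[
x(u)=x_Q+2^{-2\rho}y(u)+O(2^{-4\rho}).
\]
The error term is negligible up to time $R$, by shadowing. Let $S\subset\R^d$ be the open $2^{1-\Delta}$-neighbourhood of the bounded set
\[
S_0=\{tA_Q^{-1}\xi_{y(u)}:\ Q\in\mathcal Q,\ u\in Q\cap E',\ 1\le t\le2\}.
\]
For a function $\varphi$ on $\R^d$ write $\varphi_s(\xi)=2^{ds}\varphi(2^s\xi)$. Fix a smooth probability density $\varphi$ supported in the unit ball, and put $\Phi=1_S*\varphi_\Delta$. Then $0\le\Phi\le1$, and $\Phi=1$ on $S_0$.

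We claim that, for $Q\in\mathcal Q$, $|y|\ll1$ and $t\asymp1$,
\begin{equation}\label{eq:claim}
tA_Q^{-1}\xi_y\in\supp\Phi\quad\Longrightarrow\quad x_Q+2^{-2\rho}y\in E(K^b)
\end{equation}
if $b$ is large enough. Up to time $2\rho$, the point $x_Q+2^{-2\rho}y$ shadows a point of $x(Q\cap E')$. At time $2\rho+s$ with $s\le\Delta$, its lattice is $g_sh(y)A_Qa\Z^d$. By \eqref{eq:norm}, the minima of this lattice are comparable to those of $a\Z^d$ for the norm
\[
v\mapsto2^{s/d}\max(|v\wedge\xi|,2^{-s}|v|),\qquad\xi=tA_Q^{-1}\xi_y .
\]
This norm depends only on $\xi$, and it changes by a bounded factor when $\xi$ moves by $O(2^{-\Delta})$ to a point of $S_0$. So from time $2\rho$ to time $R$ the profile is within $O(1)$ of that of a point of $x(E')$, possibly from another cell. A constraint is imposed separately at each time, so \eqref{eq:claim} follows.

Fix a smooth $\chi\ge0$, compactly supported in $\R^n\times(\frac12,3)$, which equals $1$ at all points $t\xi_{y(u)}$ with $1\le t\le2$. Let $V_Q=T_Q\times\R$ and
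\[
I_Q(\Psi)=\int_{V_Q}\chi(z)\Psi(A_Q^{-1}z)\,dz .
\]
Then $\vol(Q\cap E')\ll2^{-2k\rho}I_Q(\Phi)$. Fix a smooth $\psi$ supported in the unit ball with $\widehat\psi(\zeta)=1+O(|\zeta|^d)$, and write
\[
\Phi=\Phi^{\rm lo}+\Phi^{\rm hi},\qquad\Phi^{\rm lo}=\Phi*\psi_\rho .
\]

\medskip\noindent\textbf{Step 2: low frequencies.}
We have $|\Phi^{\rm lo}(\xi)|\ll2^{d\rho}\vol(\supp\Phi\cap B(\xi,2^{-\rho}))$, and $V_Q$ has codimension $m$. By Fubini's theorem,
\[
|I_Q(\Phi^{\rm lo})|\ll2^{m\rho}\vol\{z\in A_Q\supp\Phi:\dist(z,V_Q\cap\supp\chi)\ll2^{-\rho}\}.
\]
Write such a $z$ as $t\xi_y$. By \eqref{eq:claim}, the point $x_Q+2^{-2\rho}y$ lies in $E(K^b)$. It is within $O(2^{-2\rho})$ of $x_Q$ and within $O(2^{-3\rho})$ of the graph of $f$. Let $Z_Q$ be the set of points with these three properties. Then
\[
2^{-2k\rho}|I_Q(\Phi^{\rm lo})|\ll2^{(m-2k+2n)\rho}\vol Z_Q\asymp2^{mr}\vol Z_Q .
\]
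The sets $Z_Q$, over all shapes, have bounded overlap. If $b$ is large, each of their points lies within $b2^{-r}$ of $x(u)$ for a set of $u\in U''$ of volume $\gg2^{-kr}$. Hence the sum of $2^{mr}\vol Z_Q$ over all cells is bounded by a constant times the integral in the theorem.

\medskip\noindent\textbf{Step 3: high frequencies.}
The Fourier transform of $\chi|_{V_Q}$ decays rapidly away from the annihilator $N_{u_Q}\times\{0\}$ of $V_Q$. So Fourier inversion gives
\[
|I_Q(\Phi^{\rm hi})|\ll\int|\widehat{1_S}|\,|\widehat{\varphi_\Delta}|\,|1-\widehat{\psi_\rho}|\,\Theta_Q\,d\zeta,
\qquad\Theta_Q(\zeta)=(1+\dist(\zeta,\mathcal N_Q))^{-2d}.
\]
As $\dim\mathcal N_Q=m$, we have $\int|\widehat{\varphi_\Delta}|^2\Theta_Q\ll2^{m\Delta}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:cs}
\sum_{Q\in\mathcal Q}|I_Q(\Phi^{\rm hi})|^2\ll2^{m\Delta}\int|\widehat{1_S}|^2\,|1-\widehat{\psi_\rho}|^2\sum_{Q\in\mathcal Q}\Theta_Q\,d\zeta .
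\end{equation}
If $\dist(\zeta,\mathcal N_Q)\le w$, then $\mathcal N_Q$ contains a unit covector within $2w/|\zeta|$ of $\zeta/|\zeta|$. These unit covectors are covered by $O((1+2^\rho w/|\zeta|)^d)$ balls of radius $2^{-\rho}$ centred on the unit sphere. Applying Proposition \ref{prop:spread} to each centre and summing over dyadic $w\ge1$, we get
\[
\sum_{Q\in\mathcal Q}\Theta_Q(\zeta)\ll2^{(2k-m-14)\rho}\max(1,2^\rho/|\zeta|)^d .
\]
The last factor is cancelled by $|1-\widehat{\psi_\rho}(\zeta)|^2$. By Plancherel's theorem, \eqref{eq:cs} is therefore $O(2^{m\Delta+(2k-m-14)\rho})$. There are at most $2^{2k\rho}$ cells, so Cauchy--Schwarz and \eqref{eq:sizes} give
\[
2^{-2k\rho}\sum_{Q\in\mathcal Q}|I_Q(\Phi^{\rm hi})|\ll2^{(m\Delta-(m+14)\rho)/2}\ll2^{-6.9\rho}.
\]
The sum over the $O(\rho^d)$ shapes, together with the irregular cells, is $O(2^{-2.1R})$ by \eqref{eq:sizes}. This proves Theorem \ref{thm:thick}.\qed

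\section{Lower bound}\label{sec:lower}

\begin{thm}\label{thm:lower}
The set of $u\in U$ with $x(u)\in\Sing$ has Hausdorff dimension at least $k-c$.
\end{thm}

An integer covector $F=(\bar F,F_d)$ is regarded as the function $F(u)=F_d-\bar Fx(u)$. Its derivatives of order one and two are $O(H(F))$, where $H(F)=|\bar F|$. The corresponding vector of $\Lambda_t(u)^*$ has length comparable to
\[
\|F\|_{u,t}=2^{-t/d}\max\big(H(F),2^t|F(u)|\big).
\]
The successive minima $\mu_i$ of the integer covectors for this norm satisfy $\mu_i\asymp1/\lambda_{d+1-i}$.

Fix $0<\beta\le\min(\delta_0,1/(4d))$ and a cube $U'\subset\operatorname{int}U$. Put $D_r=\lceil\sqrt r\rceil$. All times in this section are at least $r_0$, which is taken sufficiently large.

\subsection{Construction of the fractal set}
A \emph{vertex} is a triple $v=(u,r,F)$, where $F$ is primitive and
\begin{equation}\label{eq:vertex}
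\begin{gathered}
F(u)=0,\qquad|\nabla F(u)|\ge H(F)/2,\\
2^{-r/d}H(F)\le2^{-D_r},\qquad\lambda_1(\Lambda_r(u))\ge2^{-4dD_r}.
\end{gathered}
\end{equation}
We call $r$ its time and put $B(v)=B(u,2^{-r})$. Let $\Sigma$ be the zero set of $F$ in $\frac12B(v)$. It is a nearly flat hypersurface of $(k-1)$-volume $\asymp2^{-(k-1)r}$. Let $\ell=\lfloor\beta r\rfloor$. A point $u_0\in\Sigma$ is \emph{$s$-balanced} if $\lambda_n/\lambda_1\le2^{D_r}$ for the lattice $\Lambda_{r+s}(u_0)$. The vertex is \emph{fertile} if, for some $s$ with $r^{3/4}\le s\le\ell$, the $s$-balanced points make up a proportion at least $1/(2\ell)$ of $\Sigma$.

\begin{lem}\label{lem:sons}
To a fertile vertex $v$ with time $r$ one can attach a set of vertices $v'$, called its sons, with a common time $r'$ and the following properties.
\begin{enumerate}
\item[(a)] $r+r^{3/4}\le r'\le(1+2\beta)r$, and there are at least $2^{(k-c)(r'-r)-O(\sqrt r)}$ sons.
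\item[(b)] The balls $3B(v')$ are disjoint and contained in $B(v)$.
\item[(c)] On each $B(v')$ one has $\mu_1\ll2^{-D_r}$ at all times $r\le t\le r'$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $s$ be as in the definition. Write $D=D_r$, $H=H(F)$ and
\[
\tau=r+s,\qquad\tau'=\tau+3dD,\qquad H_1=2^{D+\tau/n}H^{-1/n},\qquad r'=\tau'+\lfloor\log(H_1/H)\rfloor .
\]
By \eqref{eq:vertex} we have $H=2^{r/d+O(D)}$, so $r'-\tau'=s/n+O(D)$. Moreover
\begin{equation}\label{eq:switch}
2^{-\tau'}H\asymp2^{-r'}H_1,\qquad2^{-r'/d}H_1\asymp(2^{-\tau'}HH_1^n)^{1/d}\le2^{-2D}.
\end{equation}

Choose $\gg2^{(k-1)s}/\ell$ points of $\Sigma$ which are $s$-balanced and $10\cdot2^{-\tau}$-separated. Let $u_0$ be one of them. At $(u_0,\tau)$ we have $\mu_2\gg2^{-D}\mu_d\gg2^{-D}$, whereas $\|F\|_{u_0,\tau}\le2^{-D-s/d}$. As $F$ is primitive, $\mu_1=2^{-\tau/d}H$. By Minkowski's second theorem,
\begin{equation}\label{eq:mud}
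\mu_d\ll2^D\mu_1^{-1/n}=2^{-\tau/d}H_1\qquad\text{at }(u_0,\tau).
\end{equation}

Let $e\in\R^k$ be a unit vector orthogonal to $\nabla F(u_0)$. Let $\hat e$ be the unit covector in the direction of $\partial_ex(u_0)$, and note that $|\partial_ex|\ge1$. Let $L$ be a large constant; in this paragraph and the next, implied constants in upper bounds do not depend on it. By \eqref{eq:mud} and the bound for the covering radius, there is an integer covector $G$ with
\begin{equation}\label{eq:G}
|\bar G-LH_1\hat e|\ll H_1,\qquad|G(u_0)|\ll2^{-\tau}H_1 .
\end{equation}
Thus $|\partial_eG|\ge0.9LH_1$ on $B(v)$. Starting from $u_0+2^{-\tau'}\nabla F(u_0)/|\nabla F(u_0)|$ and moving at most $2^{-\tau}$ in the direction $\pm e$, we reach a zero $u_1$ of $G$. By Taylor's formula, $F(u_1)=2^{-\tau'}|\nabla F(u_0)|+O(2^{-2\tau}H)$. So on the ball $B_1=B(u_1,2^{-\tau'}/L)$ we have
\begin{equation}\label{eq:B1}
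|F|\asymp2^{-\tau'}H,\qquad|G|\ll2^{-\tau'}H_1 .
\end{equation}

Choose a maximal $10\cdot2^{-r'}$-separated subset of $\frac12B_1$. For a point $u_2$ in it, let $q$ be the integer nearest to $G(u_2)/F(u_2)$, and put $G'=G-qF$. By \eqref{eq:B1} we have $|q|H\ll H_1$. Hence
\[
|\bar G'-LH_1\hat e|\ll H_1,\qquad|G'(u_2)|\le|F(u_2)|\ll2^{-r'}H_1 .
\]
For large $L$ it follows that $|\partial_eG'|\ge H(G')/2$ on $B(v)$, and that $G'$ has a zero $u'$ within $2^{-r'}$ of $u_2$. We now fix $L$. The son attached to $(u_0,u_2)$ is $(u',r',F')$, where $F'$ is the primitive part of $G'$.

The first two conditions in \eqref{eq:vertex} hold by construction, and the third follows from \eqref{eq:switch}. For the fourth, \eqref{eq:mud} gives $d$ independent integer covectors $G_i$ with $H(G_i)\ll H_1$ and $|G_i(u')|\ll2^{-\tau}H_1$. By \eqref{eq:B1}, subtracting multiples of $F$ makes their values at $u'$ of size $O(2^{-r'}H_1)$, while their heights become $O(2^{3dD}H_1)$. Together with $F$ they span the dual space. So $\mu_d\ll2^{3dD}$ at $(u',r')$, as required.

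The logarithm of the number of sons is at least $(k-1)s+k(r'-\tau')-O(\log r)$. Since $r'-r=s/c+O(D)$, this proves (a). Property (b) follows from the separation of the points $u_0$ and $u_2$. Finally, by \eqref{eq:B1} and \eqref{eq:switch}, on $B_1$ and for $r\le t\le r'$ we have
\[
\|F\|_{\cdot,t}\ll\max(2^{-r/d}H,\,2^{-r'/d}H_1)\le2^{-D}.
\]
This proves (c).
\end{proof}

To start the construction, let $t_0=r_0-2dD_{r_0}$. By \eqref{eq:ap3}, there are $\gg2^{kt_0}$ points of $\frac12U'$ which are $10\cdot2^{-t_0}$-separated and have $\mu_d\ll1$ at time $t_0$. At each of them choose $G$ as in \eqref{eq:G}, with $\tau=t_0$, $H_1=2^{t_0/d}$ and any unit vector $e$. It has a zero $u$ within $2^{-t_0}$ of that point. With $F$ the primitive part of $G$, the triple $(u,r_0,F)$ is a vertex. These $2^{kr_0-O(\sqrt{r_0})}$ vertices are the \emph{roots}. Attach sons to every fertile vertex, and continue indefinitely. Infertile vertices have no sons.

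If a vertex $v$ of this forest has time $r$, then on $B(v)$
\begin{equation}\label{eq:history}
2^{-t/d}\le\lambda_1(\Lambda_t)\le2^{-\sqrt t/(2n)}\qquad(r_0\le t\le r).
\end{equation}
The upper bound follows from (c) and $\lambda_1\ll\mu_1^{1/n}$. The lower bound follows from \eqref{eq:vertex}, since consecutive times differ by a factor at most $1+2\beta$. In particular, every infinite path converges to a point $u$ with $x(u)\in\Sing$.

\subsection{The lower bound calculation}
Distribute a unit weight equally among the roots, and divide the weight of each fertile vertex equally among its sons. Along a path with times $r_0<r_1<\dots<r$, property (a) gives $\sum\sqrt{r_i}\ll r^{3/4}$. So a vertex with time $r$ has weight at most
\begin{equation}\label{eq:weight}
2^{-kr+c(r-r_0)+O(r^{3/4})}.
\end{equation}

\begin{lem}\label{lem:survive}
If $r_0$ is large, the infertile vertices have total weight less than $1/2$.
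\end{lem}

\begin{proof}
Let $v$ be infertile with time $r$. At least half of $\Sigma$ is $s$-balanced for no $s$ in $[r^{3/4},\ell]$. The $2^{-r-\ell}$-neighbourhood of this part of $\Sigma$ lies in $B(v)$ and has volume $\gg2^{-kr-\ell}$. By shadowing, its points satisfy \eqref{eq:history} and
\begin{gather*}
\lambda_1(\Lambda_{r_0})\ge2^{-5d\sqrt{r_0}},\qquad\lambda_1(\Lambda_r)\ge2^{-5d\sqrt r},\qquad\lambda_d(\Lambda_{r+\ell})\ge2^{\ell/d},\\
\frac{\lambda_n}{\lambda_1}(\Lambda_{r+s})\ge2^{\sqrt r/2}\quad(r^{3/4}\le s\le\ell).
\end{gather*}
These conditions form a constraint of length $r+\ell$, which does not depend on $v$. Apply Theorem \ref{thm:thick} to it, with $U''\subset\operatorname{int}U$.

By Lemma \ref{lem:wait}, the inner volume is at most $2^{-5\ell/4+O(r^{3/4})}$. It vanishes unless $u$ satisfies \eqref{eq:cusp} with $R=r$ and $\Xi=2^{O(\sqrt{r_0})}$, where $\eps$ is given by Proposition \ref{prop:cusp} for $U''$ and $\eta=\beta/8$. Vertices with the same time have disjoint balls. So the number of infertile vertices with time $r$ is
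\[
\ll2^{kr+\ell}\Big(2^{-5\ell/4-c(r-r_0)+\beta r/8+O(r^{3/4})}+2^{-2.1r}\Big).
\]
By \eqref{eq:weight}, their total weight is at most $2^{-\beta r/8+O(r^{3/4})}$. The sum over $r\ge r_0$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
The weights define a random path. By Lemma \ref{lem:survive}, it is infinite with probability at least $1/2$. Let $\nu$ be the distribution of its limit point on this event.

Given $t\ge r_0$, consider the vertices $v$ whose time is at most $t$ and whose sons have time greater than $t$. Their balls carry $\nu$, and by (b) the balls $3B(v)$ are disjoint. So a set of diameter $2^{-t}$ meets at most one $B(v)$. The time of this $v$ is at least $t/(1+2\beta)$. By \eqref{eq:weight}, the set has measure at most
\[
2^{-(k-c)t/(1+2\beta)+O(t^{3/4})}.
\]
The mass distribution principle gives dimension at least $(k-c)/(1+2\beta)$. Now let $\beta\to0$.
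\end{proof}

\section{Upper bound}\label{sec:upper}

\begin{thm}\label{thm:upper}
Let $0<\eta<1$ and let $U_1\subset\operatorname{int}U$ be a cube. There is $\eps_1>0$ such that the set of $u\in U_1$ with $\limsup_t\lambda_1(\Lambda_t(u))<\eps_1$ has Hausdorff dimension at most $k-c+\eta$.
\end{thm}

\begin{proof}
Let $C$ be such that $\lambda_1(\Lambda_t(u))$ changes by a factor at most $C$ when $u$ moves by $2^{-t}$. We first remove the set $X$ of $u\in U_1$ with $\lambda_1(\Lambda_t(u))\le C2^{-1.1t/d}$ for infinitely many $t$. By \eqref{eq:ap2}, for a given large $t$ the $2^{-t}$-neighbourhood of the set of such $u$ has volume
\[
\ll2^{(m-1.1(k+1))t/d}\le2^{-t},
\]
because $k\ge20m$. So that set is covered by $O(2^{(k-1)t})$ balls of radius $2^{-t}$. Hence $\dim_HX\le k-1<k-c$.

Choose a cube $U'\subset\operatorname{int}U$ containing $U_1$ in its interior. Let $\eps$ be given by Proposition \ref{prop:cusp}, and put $\eps_1=\eps/C$. Every remaining point belongs, for some $r_0$, to
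\[
Y_{r_0}=\{u\in U_1:C2^{-1.1t/d}\le\lambda_1(\Lambda_t(u))\le\eps/C\text{ for all }t\ge r_0\}.
\]
For large $R$, the $2^{-R}$-neighbourhood of $Y_{r_0}$ satisfies \eqref{eq:cusp} with $\Xi=2^{1.1r_0}$. So it has volume $O_{r_0}(2^{-(c-\eta)R})$. Hence $Y_{r_0}$ has upper box dimension at most $k-c+\eta$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:improve}]
If $x\in\DI(\eps)$, then taking $T=\eps^{1/d}2^{nt/d}$ in the definition gives $\lambda_1(\Lambda_t(x))\ll\eps^{1/d}$ for all large $t$. The closure of $V$ is covered by finitely many pieces $x(U_1)$ of charts. So Theorem \ref{thm:upper} gives
\[
\limsup_{\eps\to0}\dim_H(V\cap\DI(\eps))\le k-c .
\]
Theorem \ref{thm:lower}, applied to a chart inside $V$, gives $\dim_H(V\cap\Sing)\ge k-c$. Since $\Sing\subset\DI(\eps)$, this proves Theorem \ref{thm:improve} and shows that $\dim_H(V\cap\Sing)=k-c$. The manifold $M$ is a countable union of such sets $V$, so Theorem \ref{thm:main} follows. Corollary \ref{cor:sphere} is the case $m=1$ with $k=n-1\ge120$.
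\end{proof}

\end{document}
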